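\documentclass[12pt, oneside]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\so}{\mathfrak{so}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

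\title{Necessary and Sufficient Structure Conditions\\
for Critical Elliptic Systems in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all conformally invariant pointwise conditions on the potential
$\Omega$ which force weak solutions of the planar system
$-\Delta u=\Omega\cdot\nabla u$ to be continuous. For $L^2$ potentials, the
matrices must be block triangular with antisymmetric diagonal blocks in some
basis. This is a converse to Rivi\`ere's theorem. For bounded solutions with
quadratic growth, the antisymmetric blocks may be followed by arbitrary blocks of
size one, and nothing else is allowed. In particular, for an irreducible family
of matrices of size at least two, antisymmetry is necessary even for bounded
solutions with quadratic growth. The counterexamples are built on infinite trees
of annuli, and they cover cases in which no radial counterexample exists.
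\end{abstract}

\section{Introduction}

\subsection{Critical elliptic systems}

Many two-dimensional problems in geometry and in stochastic games lead to a
system of the form
\begin{align}\label{sys}
  -\Delta u=\Omega\cdot\nabla u:=\Omega_1\partial_1u+\Omega_2\partial_2u
\end{align}
on the unit disc $D\subset\R^2$. Here the potential $\Omega=(\Omega_1,\Omega_2)$
is a pair of square-integrable $n\times n$ matrix fields, and a solution is a map
$u\in W^{1,2}(D;\R^n)$ which satisfies \eqref{sys} in the sense of
distributions. The right-hand side is merely integrable, which just fails to
imply that $u$ is continuous. The regularity problem for \eqref{sys} has four
versions, according to whether one knows in advance
\begin{enumerate}
  \item nothing more,
  \item that $u$ is bounded,
  \item that the growth is quadratic, i.e.\ $\abs{\Omega}\leq C(1+\abs{\nabla u})$, or
  \item that $u$ is bounded and the growth is quadratic.
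\end{enumerate}

When $n=1$, solutions are H\"older continuous in the last case, by the theory of
Ladyzhenskaya and Ural'tseva \cite{LU68}. For systems this is false: in
\cite{Fre73}, Frehse observed that the map with components
$\cos\log\log(1/\abs{x})$ and $\sin\log\log(1/\abs{x})$ solves a system with
quadratic growth near the origin. Some further hypothesis is therefore needed,
and much of the subject consists of the search for one. Smallness and one-sided
conditions involving the values of $u$ were found by Hildebrandt and Widman
\cite{HW75} and by Wiegner \cite{Wie81}; see \cite{BF13} and \cite{BBF15} for
later results and counterexamples.

Two conditions of a purely algebraic kind are known. The first is the triangular
structure of Bensoussan and Frehse \cite{BF02}, which comes from Bellman systems
and gives continuity in case 4. The second was discovered by Rivi\`ere
\cite{Riv07}: if $\Omega_1$ and $\Omega_2$ are antisymmetric, then solutions are
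continuous already in case 1. His theorem contains H\'elein's regularity theorem
for harmonic maps \cite{Hel02}, and it settled conjectures of Heinz and
Hildebrandt.

This raises the question of which other structures have the same effect. Zhu
\cite{Zhu13} set out to find how far Rivi\`ere's theory extends without
antisymmetry. He proved regularity for potentials which, after a change of gauge,
are the sum of an antisymmetric and an almost divergence-free term, and he gave
an unbounded solution with a potential in $\so(1,1)$. Other results with
differential conditions on the coefficients appear in \cite{HSZ08}, \cite{DLR21}
and, most recently, \cite{DiF26}. In a different direction, \cite{MS26} and
\cite{Sch26} show that antisymmetry is not enough for the conformal $p$-Laplacian
in higher dimensions. These works give sufficient conditions or particular
counterexamples. To our knowledge, no necessary and sufficient condition has been
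available in any of the four cases.

\subsection{Our results}

We consider all conditions of the form $\Omega(x)\in\sK$, where $\sK$ is a set of
pairs of matrices which, like \eqref{sys} itself, is unchanged by conformal
changes of the variable $x$. The basic example is the requirement that $\Omega_1$
and $\Omega_2$ belong to a given linear space of matrices. For such conditions we
solve all four versions of the problem.

\paragraph{A converse to Rivi\`ere's theorem.}
Theorem \ref{thm:linear} shows that cases 1, 2 and 3 have the same answer.
Solutions are continuous if and only if there is a basis of $\R^n$ in which all
matrices occurring in $\sK$ are block lower triangular with antisymmetric
diagonal blocks. Sufficiency follows quickly from the work of Rivi\`ere and of
Sharp and Topping \cite{ST13}, so the content of the theorem is that there are no
other examples. The condition cannot be checked one matrix at a time: in Example
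\ref{exa:nilpotent} every matrix is nilpotent, and yet regularity fails in all
four cases.

\paragraph{Bounded solutions with quadratic growth.}
Our main result, Theorem \ref{thm:main}, deals with case 4. Here solutions are
continuous if and only if the matrices have the form
\begin{align}\label{form}
  \begin{pmatrix} R & 0\\ * & T\end{pmatrix}
\end{align}
in some basis, where $R$ is block lower triangular with antisymmetric diagonal
blocks and $T$ is lower triangular. Either of $R$ and $T$ may be absent. Thus the
mechanisms of Rivi\`ere and of Bensoussan and Frehse are the only two, and they
can be combined in only one order. Antisymmetric equations may drive scalar ones,
but the opposite coupling can destroy continuity (Example \ref{exa:order}).

\paragraph{Branching singularities.}
Frehse's example is radial, but radial examples cannot prove Theorem
\ref{thm:main}; see Example \ref{exa:lorentz}. Our solutions are instead modeled
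on an infinite tree of nested annuli. The flux of the solution through a circle
can be changed in two ways:
\begin{enumerate}
  \item across a long annulus, the potential multiplies it by a prescribed
  element of the group generated by $\sK$, and
  \item between annuli, it can be divided into finitely many summands, each of
  which enters a smaller disc.
\end{enumerate}
If these two operations can drive the total flux to zero, then no source is left
on the limiting Cantor set and we obtain a weak solution. The only obstruction
turns out to be an invariant norm. The harder task is to keep the solution
bounded while the flux is removed, and this is where non-real eigenvalues enter.
Trees of splittings are familiar from the laminates of convex integration
\cite{MuSv03}, although here it is the flux, not the gradient, that is split.

We do not treat conditions on the derivatives of $\Omega$, conditions that
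involve the values of $u$, or domains of higher dimension. Our counterexamples
also depend measurably on $x$, so we do not classify autonomous systems.

\subsection{Structure of the paper}

The rest of this section sets up notation. In Section \ref{sec:linear} we attach
a subspace, the core, to each structure, explain how trees give rise to
solutions, and prove Theorem \ref{thm:linear}. Section \ref{sec:quadratic} is
devoted to Theorem \ref{thm:main}, and Section \ref{sec:examples} applies both
theorems to some concrete families of matrices.

\subsection{Notations and preliminaries}

\paragraph{Matrices.} We write $M_n$ for the real $n\times n$ matrices,
$\abs{\cdot}$ for Euclidean norms and $\norm{\cdot}$ for operator norms. Complex
numbers act on $M_n\times M_n$ by
\begin{align*}
  (s+it)(A,A')=(sA-tA',\ tA+sA').
\end{align*}
Replacing $(u,\Omega)$ by $(Su,S\Omega S^{-1})$, with $S$ constant and
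invertible, preserves \eqref{sys}. We are therefore free to choose the basis of
$\R^n$.

\paragraph{Trees.} All trees have a root $o$, and $\abs{v}$ denotes the
generation of the vertex $v$. We write $v'\prec v$ if $v'$ is a strict ancestor
of $v$, and we use $\sum_w$ for a sum over the children $w$ of $v$.

\paragraph{The antisymmetric case.} We use Rivi\`ere's theorem in the following
form, which is part of Theorem 1.1 of \cite{ST13}.

\begin{theorem}\label{thm:ST}
Let $1<p<2$, let $\Omega_1,\Omega_2\in L^2(D;\so(n))$ and let $f\in L^p(D;\R^n)$.
If $u\in W^{1,2}(D;\R^n)$ is a weak solution of
$-\Delta u=\Omega\cdot\nabla u+f$, then $u\in W^{2,p}_{\loc}(D)$.
\end{theorem}

\section{Linear systems with $L^2$ potentials}\label{sec:linear}

\subsection{Structures and their cores}

\begin{definition}
A \define{structure} is a nonempty set $\sK\subset M_n\times M_n$ which is stable
under multiplication by complex numbers. A \define{$\sK$-solution} is a solution
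$u$ of \eqref{sys} with $\Omega\in L^2$ and $\Omega(x)\in\sK$ a.e.
\end{definition}

From now on we fix a structure $\sK$, and we let $V\subset M_n$ be the linear
span of the first components of its elements. Multiplication by $-i$ shows that
$V$ contains the second components as well. A subspace of $\R^n$ is
\define{invariant} if every $A\in V$ maps it into itself. If $F'\subset F$ are
invariant, then $V$ acts on $F/F'$. We call $F/F'$ \define{antisymmetric} if it
has an inner product for which all elements of $V$ act antisymmetrically.

\begin{lemma}\label{lem:core}
There is a unique invariant subspace $E$ with the following two properties:
\begin{enumerate}
  \item there are invariant subspaces
  $\R^n=F_0\supset F_1\supset\dots\supset F_l=E$, with $l\geq0$, such that each
  $F_j/F_{j+1}$ is antisymmetric, and
  \item no nonzero quotient of $E$ is antisymmetric.
\end{enumerate}
It is contained in every invariant subspace which has the first property.
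\end{lemma}

\begin{proof}
Start from $F_0=\R^n$, and pass from $F_j$ to a proper invariant subspace with
antisymmetric quotient for as long as this is possible. The process ends at a
subspace $E$ with both properties. Now let $(F'_j)$ be any chain as in 1. If
$E\subset F'_j$, then $E/(E\cap F'_{j+1})$ embeds in $F'_j/F'_{j+1}$. It is
therefore antisymmetric, hence zero. By induction $E$ lies in every $F_j'$, which
proves the last assertion and uniqueness.
\end{proof}

We call $E$ the \define{core} of $\sK$. Choosing orthonormal bases in the
quotients, we see that $E=\{0\}$ if and only if there is a basis in which all
elements of $V$ are block lower triangular with antisymmetric diagonal blocks.
This normal form is also the one found for distal linear groups in \cite{CG74},
a fact which we will not need.

\begin{theorem}\label{thm:linear}
The following are equivalent.
\begin{enumerate}
  \item The core of $\sK$ is $\{0\}$.
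  \item Every $\sK$-solution belongs to $W^{2,p}_{\loc}(D)$ for all $p\in(1,2)$.
  \item Every bounded $\sK$-solution is continuous.
  \item Every $\sK$-solution with $\abs{\Omega}\leq C\abs{\nabla u}$ for some $C$
  is continuous.
\end{enumerate}
If the core is not $\{0\}$, then 3 and 4 fail for potentials of arbitrarily small
$L^2$ norm.
\end{theorem}

\subsection{From cascades to solutions}

Fix finitely many elements $(B_j,B_j')\in\sK$ such that the $B_j$ form a basis of
$V$. Let $G$ be the group generated by the matrices $e^{tB_j}$, $t\in\R$. A
subspace is invariant if and only if it is preserved by $G$.

A \define{control} of length $\ell\geq2$ is a piecewise constant function $A$ on
$[0,\ell]$ which takes values in $\{0\}\cup\{\pm B_j\}$ and vanishes on $[0,1]$
and on $[\ell-1,\ell]$. Its \define{path} is the solution $\gamma$ of
$\gamma'=A\gamma$, $\gamma(0)=I$, and its \define{endpoint} is $\gamma(\ell)$.
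By the definition of $G$, there is a control whose path visits any given finite
subset of $G$ and ends at any given element of $G$. We write $\hat A(s)\in\sK$
for $\pm(B_j,B_j')$ when $A(s)=\pm B_j$, and we set $\hat A(s)=0$ when $A(s)=0$.

\begin{definition}\label{def:cascade}
A \define{cascade} is a tree in which each vertex $v$ carries a control $A_v$ of
length $\ell_v$, a \define{flux} $z_v:[0,\ell_v]\to\R^n$ with $z_v'=A_vz_v$, and
a \define{speed} $\omega_v>0$. We require that, for some $\Lambda\geq2$,
\begin{enumerate}
  \item each $v$ has at least one and at most $\Lambda$ children, and
  $z_v(\ell_v)=\sum_wz_w(0)$,
  \item $\ell_v\leq\Lambda$ and $\abs{z_v}\leq\Lambda\omega_v$ for each $v$,
  \item $\omega_w\leq\omega_v$ whenever $w$ is a child of $v$, and
  $\sum_v\omega_v<\infty$, and
  \item $\abs{z_v(0)}\geq\omega_v/\Lambda$ for infinitely many $v$.
\end{enumerate}
The \define{displacement} and the \define{position} of $v$ are
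\begin{align*}
  \delta_v=\frac1{\omega_v}\int_0^{\ell_v}z_v\,ds
  \qquad\text{and}\qquad y_v=\sum_{v'\prec v}\delta_{v'}.
\end{align*}
The cascade is \define{bounded} if $\sup_v\abs{y_v}<\infty$. It is
\define{natural} if $\abs{z_v}\geq\omega_v/\Lambda$ on $[0,\ell_v]$ for every $v$.
\end{definition}

The next result contains all the analysis needed for our counterexamples.

\begin{proposition}\label{pro:realize}
If a cascade exists, then there are discontinuous $\sK$-solutions with
$\norm{\Omega}_{L^2}$ arbitrarily small. They can be taken bounded if the cascade
is bounded, and with $\abs{\Omega}\leq C\abs{\nabla u}$ if it is natural. If the
cascade has both properties, then so do the solutions.
\end{proposition}

\begin{proof}
We begin with two normalizations, neither of which changes the set of positions.
First, going down the tree, replace the subtree of each child by two copies of it
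in which all fluxes and speeds are halved. After doubling $\Lambda$, we have a
cascade with $\omega_w\leq\omega_v/2$ for each child $w$ of $v$. Second, multiply
all fluxes and speeds by one constant, so that $\varepsilon:=\sum_v\omega_v\leq1$
is as small as we please. Below, the constants implied by $\lesssim$ depend only
on $n$, $\Lambda$ and the pairs $(B_j,B_j')$.

\medskip\noindent\emph{Step 1: the annuli.}
We attach to each vertex a disc $D_v$ with center $x_v$ and radius $\rho_v$,
starting with $D_o=D$. Given $D_v$, set $\sigma_v=\rho_ve^{-\ell_v/\omega_v}$.
The discs of the children of $v$ have radius $\sigma_v/(4\Lambda)$, and their
centers are equally spaced on the circle $\abs{x-x_v}=\sigma_v/2$. They are
disjoint and lie in $\{\abs{x-x_v}<\sigma_v\}$. Hence the annuli
$N_v=\{\sigma_v<\abs{x-x_v}<\rho_v\}$ are pairwise disjoint.

On $N_v$ we write $x-x_v=re^{i\theta}$ and
$s=\omega_v\log(\rho_v/r)\in(0,\ell_v)$, and we define
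\begin{align*}
  \Omega=\frac{\omega_v}{r}\,e^{i\theta}\hat A_v(s),\qquad
  U_v=\frac1{\omega_v}\int_0^sz_v .
\end{align*}
We set $\Omega=0$ outside the annuli. We extend $U_v$ by $0$ outside $D_v$ and by
$\delta_v$ on the inner disc. The potential takes values in $\sK$, and within
$N_v$ it is supported in
\begin{align*}
  N_v'=\{\sigma_ve^{1/\omega_v}\leq r\leq\rho_ve^{-1/\omega_v}\}.
\end{align*}
On $N_v$ we have
$\Omega_1\cos\theta+\Omega_2\sin\theta=\omega_vA_v(s)/r$ and
$\partial_rU_v=-z_v(s)/r$, so that
\begin{align*}
  -\Delta U_v=-\frac{\omega_v}{r^2}A_v(s)z_v(s)=\Omega\cdot\nabla U_v
  \quad\text{in }N_v.
\end{align*}
Let $\lambda_v^+$ and $\lambda_v^-$ be the uniform measures of mass $2\pi$ on the
outer and the inner boundary circle of $N_v$. Taking the jumps of
$\partial_rU_v$ into account, we get
\begin{align}\label{neck}
  -\Delta U_v=\Omega\cdot\nabla U_v+z_v(\ell_v)\lambda_v^--z_v(0)\lambda_v^+
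  \quad\text{in }\R^2.
\end{align}
Since $dr/r=-ds/\omega_v$, we also have
$\int_{N_v}(\abs{\Omega}^2+\abs{\nabla U_v}^2)\lesssim\omega_v$. Therefore
$\norm{\Omega}_{L^2}^2\lesssim\varepsilon$, and $U=\sum_vU_v$ converges in
$W^{1,2}_0(D)$.

\medskip\noindent\emph{Step 2: the junctions.}
To cancel the measures in \eqref{neck}, set
\begin{align*}
  H_v(x)=\sum_wz_w(0)\log\frac{\max(\abs{x-x_v},\sigma_v)}{\max(\abs{x-x_w},\rho_w)}.
\end{align*}
Because $\sum_wz_w(0)=z_v(\ell_v)$, this function satisfies
\begin{align}\label{junction}
  -\Delta H_v=\sum_wz_w(0)\lambda_w^+-z_v(\ell_v)\lambda_v^-.
\end{align}
Moreover,
\begin{align}\label{Hbounds}
  \abs{H_v}\lesssim\omega_v,\qquad
  \abs{\nabla H_v(x)}\lesssim\frac{\omega_v\sigma_v}{(\sigma_v+\abs{x-x_v})^2},
\end{align}
and in particular $\norm{\nabla H_v}_{L^2}\lesssim\omega_v$. Thus $H=\sum_vH_v$
converges uniformly and in $W^{1,2}(D)$. Now add \eqref{neck} and
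\eqref{junction} over $\abs{v}\leq k$. The only singular term left in $D$ is
$\sum_{\abs{v}=k+1}z_v(0)\lambda_v^+$, whose total variation tends to $0$ as
$k\to\infty$. Consequently,
\begin{align}\label{approx}
  -\Delta(U+H)=\Omega\cdot\nabla(U+H)-f\quad\text{in }D,
  \qquad\text{where }f=\Omega\cdot\nabla H.
\end{align}

\medskip\noindent\emph{Step 3: the error is subcritical.}
Let $x\in N_v'$, so that $2\sigma_v\leq r\leq\rho_v/2$. If $v'$ is $v$ or a
descendant of $v$, then $\sigma_{v'}\leq\sigma_v$ and $\abs{x-x_{v'}}\geq r/2$.
In this case \eqref{Hbounds} gives
$\abs{\nabla H_{v'}(x)}\lesssim\omega_{v'}\sigma_v/r^2$. If $v'\prec v$, then
$\sigma_{v'}\geq\rho_v$. For all remaining $v'$ we have $x_{v'}\notin D_v$, so
$\abs{x-x_{v'}}\geq\rho_v/2$. In these two cases \eqref{Hbounds} gives
$\abs{\nabla H_{v'}(x)}\lesssim\omega_{v'}/\rho_v$. Summing over $v'$ and using
the definition of $N'_v$, we obtain
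\begin{align*}
  \abs{\nabla H}\lesssim e^{-1/\omega_v}/r\quad\text{on }N_v'.
\end{align*}
The speeds are at most $1$ and are at least halved in each generation, so
\begin{align*}
  \log\frac1{\sigma_v}\leq(\Lambda+\log4\Lambda)\sum_{v'\preceq v}\frac1{\omega_{v'}}
  \leq\frac1{\beta\omega_v},\qquad\text{where }\beta=\frac1{2(\Lambda+\log4\Lambda)}.
\end{align*}
It follows that $e^{-1/\omega_v}\leq\sigma_v^\beta\leq r^\beta$ on $N_v'$, and
hence
\begin{align}\label{error}
  \abs{\nabla H}\lesssim r^{\beta-1}\quad\text{and}\quad
  \abs{f}\lesssim\omega_vr^{\beta-2}\quad\text{on }N_v'.
\end{align}
Define $p\in(1,2)$ by $2/p=2-\beta/2$. Then $(2-\beta)p<2$, so
$\norm{f}_{L^p(N_v')}\lesssim\omega_v$. As $f$ vanishes off the sets $N'_v$, we
conclude that $\norm{f}_{L^p(D)}\lesssim\varepsilon$.

\medskip\noindent\emph{Step 4: the correction.}
Let $p^*=2p/(2-p)>2$. For $\zeta\in W^{2,p}\cap W^{1,p}_0(D)$, the Sobolev and
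Calder\'on--Zygmund inequalities give
\begin{align*}
  \norm{\Omega\cdot\nabla\zeta}_{L^p}
  \lesssim\norm{\Omega}_{L^2}\norm{\nabla\zeta}_{L^{p^*}}
  \lesssim\varepsilon^{1/2}\norm{\Delta\zeta}_{L^p}.
\end{align*}
For small $\varepsilon$, a Neumann series therefore produces $\zeta$ in this
space with
\begin{align*}
  -\Delta\zeta=\Omega\cdot\nabla\zeta+f,\qquad
  \norm{\nabla\zeta}_{L^{p^*}}\lesssim1 .
\end{align*}
By \eqref{approx}, $u=U+H+\zeta$ is a $\sK$-solution. Both $H$ and $\zeta$ are
continuous on $\overline D$.

\medskip\noindent\emph{Step 5: properties of $u$.}
On $N_v$ we have $U=y_v+U_v$. Since $A_v=0$ on $[0,1]$, the values of $U$ at
$s=0$ and at $s=1$ differ by $z_v(0)/\omega_v$. By condition 4 of Definition
\ref{def:cascade}, the oscillation of $U$ is at least $1/\Lambda$ on arbitrarily
small annuli contained in the compact set $\{\abs{x}\leq\sigma_o\}$. So $u$ has
no continuous representative on $D$.

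The partial sums $\sum_{\abs{v}\leq k}U_v$ are bounded by
$\sup_v\abs{y_v}+\Lambda^2$. Hence $u$ is bounded if the cascade is.

Finally, suppose that the cascade is natural, and let $x\in N_v'$. The disc of
radius $r/2$ about $x$ lies in $N_v$. On it, $\abs{\Omega}\lesssim1/r$ and
$\abs{f}\lesssim r^{\beta-2}$. The rescaled interior gradient estimate for
systems with bounded first-order coefficients gives
\begin{align*}
  \abs{\nabla\zeta(x)}\lesssim r^{-2/p^*}\norm{\nabla\zeta}_{L^{p^*}}+r^{\beta-1}
  \lesssim r^{\beta/2-1}.
\end{align*}
Using \eqref{error} and $r\leq e^{-1/\omega_v}$, we get
$\abs{\nabla u-\nabla U_v}\lesssim e^{-\beta/(2\omega_v)}/r$ on $N_v'$. On the
other hand, $\abs{\nabla U_v}\geq\omega_v/(\Lambda r)$. Since
$\omega_v\leq\varepsilon$, a small enough $\varepsilon$ ensures that
$\abs{\nabla u}\geq\omega_v/(2\Lambda r)\gtrsim\abs{\Omega}$ on $N_v'$ for all
$v$ simultaneously. Elsewhere $\Omega=0$.
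\end{proof}

\subsection{Splitting the flux}

The second property of the core says that any flux in $E$ can be made small by
splitting it and acting on the pieces.

\begin{lemma}\label{lem:split}
Suppose that $E\neq\{0\}$ and let $\varepsilon>0$. There are $g_1,\dots,g_N\in G$
and nonzero linear maps $P_1,\dots,P_N:E\to E$ such that
\begin{align*}
  \sum_{i=1}^NP_i=I,\qquad\sum_{i=1}^N\norm{g_iP_i}\leq\varepsilon,\qquad
  \norm{P_1+\dots+P_i}\leq2\ \text{ for each }i.
\end{align*}
We may assume that each pair $(g_i,P_i)$ occurs at least twice in the list.
\end{lemma}

\begin{proof}
For $x\in E$, let $\nu(x)$ be the infimum of $\sum_j\abs{h_jx_j}$ over all finite
decompositions $x=\sum_jx_j$ in $E$ and all $h_j\in G$. This is a $G$-invariant
seminorm, so its kernel $F$ is invariant and $G$ preserves a norm on $E/F$. A
bounded group of linear maps preserves an inner product. Hence $E/F$ is
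antisymmetric, and so $F=E$.

Let $(e_k)$ be an orthonormal basis of $E$. As $\nu(e_k)=0$, we can write
$e_k=\sum_jx_{kj}$ with $x_{kj}\neq0$ and
$\sum_{k,j}\abs{h_{kj}x_{kj}}\leq\varepsilon$ for suitable $h_{kj}\in G$. The
maps $x\mapsto\langle x,e_k\rangle x_{kj}$, paired with the $h_{kj}$, have the
first two properties. Now divide each map by an integer $L\geq2$ and repeat the
whole list $L$ times. The partial sums become $(j/L)I+O(1/L)$ with
$0\leq j\leq L$, so the third property holds for large $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
Assume 1, and split $u$ into blocks $u^{(1)},\dots,u^{(l)}$ according to the
triangular form. We treat the blocks one after another, as is done in
\cite{JZ22} for linear backward stochastic equations with triangular
coefficients. The equation for $u^{(k)}$ has an antisymmetric potential, and its
source is bounded by a multiple of $\abs{\Omega}\sum_{j<k}\abs{\nabla u^{(j)}}$.
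If the earlier blocks lie in $W^{2,p}_{\loc}$ for all $p<2$, then their gradients
are locally integrable to every finite power. The source is then in $L^p_{\loc}$
for all $p<2$, and Theorem \ref{thm:ST} applies to $u^{(k)}$ on smaller discs.
This proves 2, which implies 3 and 4.

Now suppose that $E\neq\{0\}$. Apply Lemma \ref{lem:split} with
$\varepsilon=1/4$, and fix a control with endpoint $g_i$ for each $i$. Give the
root the zero control of length $2$ and a nonzero flux in $E$. A vertex $v$ has
one child for each $i$ with $P_iz_v(\ell_v)\neq0$. This child has initial flux
$P_iz_v(\ell_v)$ and carries the control with endpoint $g_i$. Every vertex then
has at least two children, and $m_v=\abs{z_v(\ell_v)}>0$ satisfies
\begin{align*}
  \sum_wm_w\leq m_v/4,\qquad\text{hence}\qquad\sum_{\abs{v}=k}m_v\leq4^{-k}m_o .
\end{align*}
Only finitely many controls occur, so $\abs{z_v(s)}$ is comparable to $m_v$,
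uniformly in $v$ and $s$. The speeds $\omega_v=m_v$ thus give a natural cascade,
and 4 fails by Proposition \ref{pro:realize}.

To disprove 3 we change the speeds. Since the tree branches at every vertex, it
contains an infinite set $S$ of vertices, none of which is an ancestor of
another. Let $k(v)$ be the distance from $v$ to the last element of $S\cup\{o\}$
on the path from $o$ to $v$, and set $\omega_v=2^{k(v)}m_v$. Then
$\omega_w\leq\omega_v/2$ for each child $w$ of $v$, and
$\sum_v\omega_v\leq\sum_k2^k4^{-k}m_o<\infty$. Condition 4 of Definition
\ref{def:cascade} holds for all $v\in S$. Finally,
$\abs{\delta_v}\leq C2^{-k(v)}$ and each branch meets $S$ at most once, so
$\abs{y_v}\leq4C$. The cascade is bounded, and Proposition \ref{pro:realize}
completes the proof.
\end{proof}

\section{Bounded solutions with quadratic growth}\label{sec:quadratic}

\subsection{The main result}

We say that the core is \define{triangular} if it has a basis in which all
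elements of $V$ act by lower triangular real matrices. The core $\{0\}$ counts as
triangular. By the last assertion of Lemma \ref{lem:core}, the core is triangular
if and only if $V$ takes the form \eqref{form} in some basis of $\R^n$.

\begin{theorem}\label{thm:main}
The following are equivalent.
\begin{enumerate}
  \item The core of $\sK$ is triangular.
  \item Every bounded $\sK$-solution with
  $\abs{\Omega}\leq C(1+\abs{\nabla u})$ for some $C$ is locally H\"older
  continuous.
  \item Every bounded $\sK$-solution with $\abs{\Omega}\leq C\abs{\nabla u}$ for
  some $C$ is continuous.
\end{enumerate}
\end{theorem}

\begin{remark}
When 3 fails, we can write $\Omega=\abs{\nabla u}K$ with $K$ bounded, measurable
and $\sK$-valued. The counterexample then solves the Carath\'eodory system
$-\Delta u=\abs{\nabla u}\,K(x)\cdot\nabla u$.
\end{remark}

Clearly 2 implies 3. The other two implications are Propositions
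\ref{pro:regular} and \ref{pro:bounded} below, the latter combined with
Proposition \ref{pro:realize}.

\subsection{Regularity in the triangular case}

We use iterated exponentials, following Bensoussan and Frehse \cite{BF02}. Our
triangular condition allows some products of gradients which theirs does not, so
we include the construction. For $\xi=(\xi_1,\dots,\xi_k)\in(\R^2)^k$, we write
$D^2\varphi(\xi,\xi)=\sum_{i,j}\partial_{ij}\varphi\ \xi_i\cdot\xi_j$.

\begin{lemma}\label{lem:lyap}
For all $k$ and all $L,M>0$ there is a smooth $\varphi:\R^k\to\R$ with
$\nabla\varphi(0)=0$ such that, on $[-M,M]^k$ and for all $\xi$,
\begin{align}\label{lyap}
  D^2\varphi(\xi,\xi)\geq\abs{\xi}^2
  +L\abs{\xi}\sum_{i=1}^k\abs{\partial_i\varphi}\sum_{j\leq i}\abs{\xi_j}.
\end{align}
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being empty. Put $K=2+L^2/4$ and
$\xi'=(\xi_2,\dots,\xi_k)$. Apply the inductive hypothesis with $2L$ in place of
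$L$, multiply the result by $K$ and add a constant. This gives a function
$\psi(y_2,\dots,y_k)$ with $\nabla\psi(0)=0$ which satisfies, on the cube,
$\psi\geq0$ and
\begin{align*}
  D^2\psi(\xi',\xi')\geq K\abs{\xi'}^2+2L\abs{\xi'}S,\qquad\text{where }
  S=\sum_{i\geq2}\abs{\partial_i\psi}\sum_{2\leq j\leq i}\abs{\xi_j}.
\end{align*}
Let $\varphi=\exp(\psi+\lambda y_1^2/2)$ with $\lambda>0$, and let
$Y=\lambda y_1\xi_1+\sum_{i\geq2}\partial_i\psi\,\xi_i$. Then
\begin{align}\label{lower}
  \varphi^{-1}D^2\varphi(\xi,\xi)
  \geq K\abs{\xi'}^2+2L\abs{\xi'}S+\lambda\abs{\xi_1}^2+\abs{Y}^2 .
\end{align}
We have $\lambda\abs{y_1}\abs{\xi_1}\leq\abs{Y}+S$. Hence, with constants
$C_1,C_2$ which do not depend on $\lambda$,
\begin{align*}
  \varphi^{-1}L\abs{\xi}\sum_i\abs{\partial_i\varphi}\sum_{j\leq i}\abs{\xi_j}
  &\leq L\abs{\xi}\big(\abs{Y}+2S+C_1\abs{\xi_1}\big)\\
  &\leq\abs{Y}^2+2L\abs{\xi'}S+(K-1)\abs{\xi}^2+C_2\abs{\xi_1}^2 .
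\end{align*}
In the second line we used $\abs{\xi}\leq\abs{\xi'}+\abs{\xi_1}$, the bound
$S\leq C\abs{\xi}$ and Young's inequality. Take $\lambda=K+C_2$ and compare with
\eqref{lower}. Since $\varphi\geq1$ on the cube, \eqref{lyap} follows.
\end{proof}

\begin{proposition}\label{pro:regular}
If the core is triangular, then statement 2 of Theorem \ref{thm:main} holds.
\end{proposition}

\begin{proof}
Write $u=(\hat u,w)$ according to \eqref{form}. The block $\hat u$ solves a
closed system to which Theorem \ref{thm:linear} applies. So $\hat u$ is locally
H\"older continuous and $h=1+\abs{\nabla\hat u}\in L^4_{\loc}$. The remaining
components satisfy, for some $L$,
\begin{align*}
  \abs{\Delta w^i}\leq L\abs{\nabla w}\sum_{j\leq i}\abs{\nabla w^j}
  +L\big(h\abs{\nabla w}+h^2\big).
\end{align*}
Take $\varphi$ from Lemma \ref{lem:lyap} with $M>2\norm{w}_{L^\infty}$. Let
$B_r\subset B_{2r}$ be concentric discs in a fixed compact subset of $D$, and let
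$c$ be the mean of $w$ on $B_{2r}\setminus B_r$. Let $\eta$ be a cut-off which is
supported in $B_{2r}$, equals $1$ on $B_r$ and has $\abs{\nabla\eta}\leq2/r$. We
test the equation for $w$ with $\eta^2\nabla\varphi(w-c)\in W_0^{1,2}\cap L^\infty$.
By \eqref{lyap} and the bound $\abs{\nabla\varphi(w-c)}\leq C\abs{w-c}$,
\begin{align*}
  \int\eta^2\abs{\nabla w}^2\leq\frac Cr\int_{B_{2r}\setminus B_r}\abs{w-c}\abs{\nabla w}
  +C\int\eta^2\big(h\abs{\nabla w}+h^2\big).
\end{align*}
The inequalities of Poincar\'e, Young and H\"older now give
\begin{align*}
  \int_{B_r}\abs{\nabla w}^2\leq C\int_{B_{2r}\setminus B_r}\abs{\nabla w}^2+Cr .
\end{align*}
Widman's hole-filling argument \cite{Wid71} applies: add
$C\int_{B_r}\abs{\nabla w}^2$ to both sides and iterate. We obtain
$\int_{B_r}\abs{\nabla w}^2\leq Cr^{2\alpha}$ for some $\alpha>0$, locally
uniformly in the center. By Morrey's lemma, $w$ is locally H\"older continuous.
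\end{proof}

\subsection{A bounded natural cascade}

In a natural cascade the displacements do not decay, so they have to be made to
cancel. The next two lemmas provide a flux which can be steered around closed
loops.

\begin{lemma}\label{lem:carrier}
If the core is not triangular, then $0\in\conv(Gq)$ for some unit vector
$q\in E$.
\end{lemma}

\begin{proof}
A maximal chain of invariant subspaces of $E$ has a quotient $W$ of dimension at
least two, and $W$ is irreducible. We claim that some $g\in G$ has a non-real
eigenvalue on $W$.

Suppose not. Let $\mathfrak h$ be the Lie algebra of the closure of the image of
$G$ in $GL(W)$. It contains the image of $V$, so it acts irreducibly. For
$X\in\mathfrak h$, all the maps $e^{tX}$ have real spectrum, and therefore so
does $X$. The invariant form $\tr(XY)$ is thus positive semidefinite on
$\mathfrak h$, and its kernel is an ideal consisting of nilpotent maps. By
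Engel's theorem, the subspace annihilated by this ideal is nonzero. It is also
invariant, so it is all of $W$ and the ideal is zero. Hence each $\ad X$ is
antisymmetric for an inner product on $\mathfrak h$. Its eigenvalues are real,
being differences of eigenvalues of $X$, so $\ad X=0$. Commuting maps with real
spectrum have a common real eigenvector, which contradicts irreducibility.

The element $g$ also has a non-real eigenvalue on $E$. So it preserves a plane in
$E$, on which it is conjugate to a positive multiple of a rotation by an angle in
$(0,\pi)$. For a unit vector $q$ in this plane, the points $q,gq,g^2q,\dots$ wind
around the origin in steps smaller than $\pi$. Their convex hull therefore
contains $0$.
\end{proof}

\begin{lemma}\label{lem:steer}
Let $q\neq0$ satisfy $0\in\conv(Gq)$, and let $Q$ be the span of $Gq$. For every
$g\in G$ and every $y\in Q$, there is a control with endpoint $g$ whose path
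satisfies $\int_0^\ell\gamma(s)q\,ds=y$.
\end{lemma}

\begin{proof}
By assumption, the convex cone generated by $Gq$ contains $-hq$ for some
$h\in G$. Being $G$-invariant, it contains $-Gq$, so it equals $Q$. Hence there
are $h_1,\dots,h_J\in G$ such that every element of $Q$ is a nonnegative
combination of the $h_jq$. Choose a control whose path visits each $h_j$ and ends
at $g$. Its integral $\int\gamma q\,ds$ lies in $Q$. At a time when $\gamma=h_j$,
insert an interval of length $t_j\geq0$ on which the control vanishes. This keeps
the endpoint and adds $\sum_jt_jh_jq$ to the integral, so any value in $Q$ can be
reached.
\end{proof}

\begin{proposition}\label{pro:bounded}
If the core is not triangular, then there is a cascade which is both bounded and
natural.
\end{proposition}

\begin{proof}
Fix $q$ as in Lemma \ref{lem:carrier}, and fix $g_i,P_i$ as in Lemma
\ref{lem:split} with $\varepsilon=1/80$. Put $c_i=2\norm{g_iP_i}>0$, so that
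$2\sum_ic_i\leq1/20$.

We grow the tree by treating vertices whose initial flux and position are known
but whose control and speed have not been chosen yet. Such a vertex is called a
\define{packet} $(m,a,y)$ if its position is $y$ and its initial flux is
$m(q+a)$, where $m\in\R\setminus\{0\}$, $a\in E$ and $\abs{a}\leq1/6$. The
\define{mass} of the packet is $\abs{m}$, and the packet is \define{clean} if
$a=0$. The idea is that the component $mq$ keeps the flux comparable to the
speed while running around closed loops. Only the small component $ma$ then
changes the position.

\medskip\noindent\emph{Step 1: exchange.}
By Lemma \ref{lem:steer}, applied to $q$ and to $g_iq$, there are controls
$A_i^+$ and $A_i^-$ with endpoints $g_i$ and $g_i^{-1}$ whose paths satisfy
\begin{align}\label{loops}
  \int\gamma_i^+q\,ds=0\qquad\text{and}\qquad\int\gamma_i^-g_iq\,ds=0 .
\end{align}
Let $(m,a,y)$ be a packet, and let $b\in E$ satisfy $\abs{b}\leq1/6$ and
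$\abs{a-b}\leq1/6$. Set $a_i=a-(P_1+\dots+P_i)b$. Then $a_0=a$, $a_N=a-b$ and
$\abs{a_i}\leq\abs{a}+2\abs{b}\leq1/2$.

For $i=1,\dots,N$ in turn, we treat a vertex with initial flux $m(q+a_{i-1})$ as
follows. We give it the control $A_i^+$, the speed $\abs{m}$, and three children
with initial fluxes
\begin{align*}
  mg_i(q+a_i),\qquad c_im\Big(q+\frac{g_iP_ib}{2c_i}\Big),\qquad
  -c_im\Big(q-\frac{g_iP_ib}{2c_i}\Big).
\end{align*}
These add up to $mg_i(q+a_{i-1})$, as required. The last two children are
packets, which we call side packets. The first child gets the control $A_i^-$,
the speed $\abs{m}$, and a single child, whose initial flux is $m(q+a_i)$. This
last vertex is the one treated in the next round.

By \eqref{loops}, each displacement in this procedure is at most a constant times
$\abs{a}+\abs{b}$. So there is a constant $C_0$ for which the procedure, which we
call \emph{exchange by $b$}, has the following effect. It uses $2N$ vertices of
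speed $\abs{m}$, and it leaves
\begin{itemize}
  \item one main packet $(m,a-b,y')$, and
  \item side packets of total mass at most $\abs{m}/20$, whose second entries
  have norm at most $\abs{b}/4$.
\end{itemize}
All the vertices and packets involved have positions within
$C_0(\abs{a}+\abs{b})$ of $y$.

\medskip\noindent\emph{Step 2: cleaning.}
Given a packet $(m,a,y)$, exchange by $b=a$, so that the main packet is clean. Do
the same to each side packet, then to their side packets, and so on indefinitely.
The side packets of order $j$ have total mass at most $20^{-j}\abs{m}$, and their
second entries have norm at most $4^{-j}\abs{a}$. Cleaning therefore leaves
countably many clean packets, of total mass at most $\frac{20}{19}\abs{m}$. The
speeds of the vertices used add up to at most $3N\abs{m}$. All positions are
within $\sum_j2C_04^{-j}\abs{a}\leq3C_0\abs{a}$ of $y$.

\medskip\noindent\emph{Step 3: moves.}
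Fix $R\geq\max(1,100C_0)$. For a clean packet $(m,0,y)$ with $\abs{y}<R$, put
$d=R-\abs{y}$ and call $\abs{m}/d$ its \define{weight}. We describe a
\emph{move}, which replaces such a packet by clean packets with positions in the
same open ball and with total weight at most $0.95\abs{m}/d$.

Suppose first that $\abs{y}\leq R/2$. The flux $mq$ is also the flux of the
packet $(6m/7,\,q/6,\,y)$, and we clean this packet. The resulting positions are
within $C_0/2\leq d/100$ of $y$. The total weight is therefore at most
\begin{align*}
  \frac67\cdot\frac{20}{19}\cdot\frac{100}{99}\cdot\frac{\abs{m}}d
  <0.95\,\frac{\abs{m}}d .
\end{align*}

Suppose next that $\abs{y}>R/2$. Let $e=y/\abs{y}$ and $\varsigma=\sgn m$, and
exchange by $b=\varsigma de/(6R)$. Note that $\abs{b}\leq1/12$ and
$4C_0\abs{b}\leq d/10$. Clean the side packets. This gives clean packets of total
mass at most $\abs{m}/19$, within $d/10$ of $y$.

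The main packet has flux $m(q-b)$. We give it the zero control of length $3R$,
the speed $\abs{m}$ and a single child. Its displacement is
\begin{align*}
  3R\varsigma(q-b)=3R\varsigma q-\tfrac12de .
\end{align*}
Clean the child. Give each resulting clean packet $(m',0,y')$ the speed
$\abs{m'}$, a single child, and a control with endpoint $I$ whose path satisfies
$\int\gamma q\,ds=-3R\varsigma\sgn(m')\,q$. Such a control exists by Lemma
\ref{lem:steer}, and its displacement is $-3R\varsigma q$. In this way we obtain
clean packets of total mass at most $\frac{20}{19}\abs{m}$, within
$4C_0\abs{b}\leq d/10$ of $y-\frac12de$.

The first family of clean packets is at distance at least $0.9d$ from the
complement of the ball, and the second at distance at least $1.4d$. Their total
weight is at most
\begin{align*}
  \Big(\frac1{19}\cdot\frac1{0.9}+\frac{20}{19}\cdot\frac1{1.4}\Big)\frac{\abs{m}}d
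  <0.95\,\frac{\abs{m}}d .
\end{align*}

In both cases the vertices used have positions of norm at most $5R$. Their speeds
add up to at most $C\abs{m}\leq CR\,\abs{m}/d$, where $C$ depends only on $N$.

\medskip\noindent\emph{Step 4: iteration.}
Let the root be the clean packet $(1,0,0)$. Apply a move to it, then to every
clean packet which that move leaves, and so on. The result is a tree in which
every vertex has a control, a speed, and one or three children. The fluxes add up
correctly at each vertex, and no child has a larger speed than its parent. The
packets left by the $k$-th round of moves have total weight at most $0.95^k/R$,
so $\sum_v\omega_v<\infty$. All positions have norm at most $5R$.

Only finitely many controls are needed: the $A_i^\pm$, the zero control of length
$3R$, and two controls with endpoint $I$. Each initial flux has the form
$\pm\omega_v(q+a)$ or $\pm\omega_vg_i(q+a)$ with $\abs{a}\leq1/2$. Hence
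$\abs{z_v(s)}/\omega_v$ is bounded above and away from zero, uniformly in $v$ and
$s$. We have built a bounded natural cascade.
\end{proof}

This completes the proof of Theorem \ref{thm:main}.

\section{Some families of matrices}\label{sec:examples}

We now take $\sK=V\times V$ for various linear spaces $V\subset M_n$. In the
irreducible case the four versions of the regularity problem coincide.

\begin{corollary}\label{cor:irreducible}
Let $n\geq2$, and suppose that $V$ has no invariant subspace other than $\{0\}$
and $\R^n$. Then exactly one of the following holds.
\begin{enumerate}
  \item $SVS^{-1}\subset\so(n)$ for some invertible $S$, and every $\sK$-solution
  is continuous.
  \item There is a bounded discontinuous $\sK$-solution with
  $\abs{\Omega}\leq C\abs{\nabla u}$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $E=\{0\}$, then irreducibility forces $\R^n$ itself to be antisymmetric, and
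Theorem \ref{thm:linear} gives 1. Otherwise $E=\R^n$, which is not triangular,
and Theorem \ref{thm:main} gives 2.
\end{proof}

\begin{example}[Indefinite metrics]\label{exa:lorentz}
For $V=\so(1,1)$ the core is $\R^2$, and it is triangular. So the unboundedness
of the solution in \cite{Zhu13} is unavoidable under quadratic growth: bounded
solutions with quadratic growth are continuous. For $V=\so(k,l)$ with $k,l\geq1$
and $k+l\geq3$, the second alternative of Corollary \ref{cor:irreducible} holds.

For $V=\so(1,l)$, such a solution cannot be radial. Indeed, in the variable
$t=\log(1/\abs{x})$ a radial solution satisfies $u''=A(t)u'$, with $A(t)\in V$,
$\abs{A}\leq C\abs{u'}$ and $u'\in L^2(0,\infty)$. The Lorentz norm of $u'$ is
constant, hence zero. If $u$ is not constant, then $u'$ never vanishes, so it
stays in one half of the light cone. The time component of $u$ is then monotone,
and its derivative is comparable to $\abs{u'}$ in absolute value. Boundedness of
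$u$ gives $u'\in L^1$, so $A\in L^1$. But then $\abs{u'}$ is bounded away from
zero, which is a contradiction.
\end{example}

\begin{example}[The order of the blocks]\label{exa:order}
Let $V$ consist of all matrices
\begin{align*}
  \begin{pmatrix}a&0&0\\ b&0&-c\\ b'&c&0\end{pmatrix},
\end{align*}
so that a scalar equation drives an antisymmetric pair. The only nontrivial
invariant subspace is the plane $\Pi=\{x_1=0\}$. Neither $\R^3$ nor $\R^3/\Pi$ is
antisymmetric, because an element of $V$ has the eigenvalue $1$ on both. Hence
$E=\R^3$. This core is not triangular, since $\Pi$ is irreducible, and so there
is a bounded discontinuous solution with quadratic growth.

For the space of transposed matrices, the core is the first coordinate axis. All
bounded solutions with quadratic growth are then continuous, although the
diagonal blocks are the same as before.
\end{example}

\begin{example}[Nilpotent potentials]\label{exa:nilpotent}
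Let $V$ consist of all matrices
\begin{align*}
  \begin{pmatrix}0&a&0\\ b&0&a\\ 0&-b&0\end{pmatrix}.
\end{align*}
Each has characteristic polynomial $\lambda^3$. For $(a,b)=(1,0)$ the only
nontrivial invariant subspaces are the spans of $e_1$ and of $e_1,e_2$, and
neither is invariant for $(a,b)=(0,1)$. Thus $V$ is irreducible. A nonzero
nilpotent matrix is not conjugate to an antisymmetric one, so the second
alternative of Corollary \ref{cor:irreducible} holds. This is so even though each
single element of $V$ spans a space for which every solution is continuous, by
Theorem \ref{thm:linear}.
\end{example}

\end{document}
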